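\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\BB{{\mathbb B}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cT{{\mathcal T}}
\def\dist{\operatorname{dist}}
\def\eps{\varepsilon}

\begin{document}

\title{Large deviations for $C^\infty$ linear cocycles and Anderson localization over hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove exponential large deviation estimates for all Lyapunov exponents of every $C^\infty$ linear cocycle over a mixing $C^\infty$ Anosov diffeomorphism or hyperbolic attractor, with respect to every H\"older equilibrium state. No fiber bunching, irreducibility or restriction on the dimensions is assumed. We deduce Anderson localization for the Schr\"odinger operators generated by the cat map and by the doubling map, for every non-constant $C^\infty$ potential, at every coupling and on the whole spectrum. The proof adapts to cocycles Zang's passage from the convergence of projective lifts to the uniform largeness of Pesin sets.

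\medskip
\noindent\textbf{MSC Class:} 37D20; 37D25; 37H15; 47B36; 60F10
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Main results}

Let $\Lambda$ be a topologically mixing hyperbolic attractor, not reduced to a point, of a $C^\infty$ diffeomorphism $f$ defined near $\Lambda$. Examples are the whole manifold for a mixing Anosov diffeomorphism, and Smale's solenoid. Let $\mu$ be the equilibrium state of a H\"older function on $\Lambda$, for instance the SRB measure or the measure of maximal entropy. These assumptions stand throughout.

A \emph{$C^\infty$ linear cocycle} is a $C^\infty$ bundle map $A$ over $f$, invertible on each fiber, of a Euclidean vector bundle of rank $d$ defined near $\Lambda$. Write $A^n(z)=A(f^{n-1}z)\cdots A(z)$, and let $\lambda_1\ge\dots\ge\lambda_d$ be the Lyapunov exponents with respect to $\mu$.

Birkhoff averages of H\"older functions deviate from their mean with exponentially small probability \cite{You90}. By subadditivity, the same is true of the upper deviations of $\frac1n\log\|A^n\|$. Lower deviations are harder, because the expansion gained along one stretch of an orbit can be undone along the next. Gou\"ezel and Stoyanov \cite{GS19} obtained exponential bounds under several structural hypotheses. For example, the cocycle may be locally constant, or have continuous holonomies and be either two-dimensional or pinching and twisting. They also showed that the bounds fail for some H\"older cocycles over subshifts. The finer results of \cite{DKP22,PP22} assume fiber bunching, which is the usual source of holonomies.

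Our first result is that smoothness alone is enough.

\begin{theoremalph}\label{thmA}
Let $A$ be a $C^\infty$ linear cocycle over $f$. For every $\eps>0$ there is $C>0$ such that, for all $1\le j\le d$ and $n\ge1$,
$$\mu\left\{z:\ \Big|\frac1n\log\|{\wedge^j}A^n(z)\|-(\lambda_1+\dots+\lambda_j)\Big|>\eps\right\}\le Ce^{-n/C}.$$
\end{theoremalph}

\begin{Remark}\noindent
\begin{enumerate}
\item The theorem applies to $A=Df$ in any dimension. It controls each exponent of an Anosov diffeomorphism, whereas the classical theory controls the sums of the positive and of the negative ones.
\item Let $E_i(z)$ be the Oseledets spaces, with exponents $\chi_i$, and put
$$K_\eps(z)=\sup_i\ \sup_{0\ne v\in E_i(z)}\ \sup_{m,n\in\ZZ}\frac{|A^n(z)v|}{|A^m(z)v|}\,e^{-(n-m)\chi_i-(|n|+|m|)\eps}.$$
The sublevel sets of $K_\eps$ are Pesin sets. It is proved in \cite{GS19} that, for a H\"older cocycle over a transitive subshift of finite type with a Gibbs measure, the estimates of Theorem \ref{thmA} imply \emph{exponential returns to Pesin sets}: for all $\eps,\delta>0$ there is $C$ with
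$$\mu\big\{z:\ \#\{0\le i<n: K_\eps(f^iz)>C\}\ge\delta n\big\}\le Ce^{-n/C}\qquad(n\geq 1).$$
This property therefore holds for every $C^\infty$ cocycle.
\end{enumerate}
\end{Remark}

Let $V$ be a real $C^\infty$ function near $\Lambda$. For $z\in\Lambda$, define an operator on $\ell^2(\ZZ)$ by
$$(H_z\psi)(n)=\psi(n+1)+\psi(n-1)+V(f^nz)\psi(n).$$
Let $H_z^+$ be the corresponding operator on $\ell^2(\ZZ_{\ge0})$, with $\psi(-1)=0$. Denote by $L(E)$ the top exponent of the cocycle
$$A_E(z)=\begin{pmatrix}E-V(z)&-1\\1&0\end{pmatrix},\qquad E\in\RR.$$

\begin{theoremalph}\label{thmB}
For $\mu$-almost every $z$, both $H_z$ and $H_z^+$ have the following properties.
\begin{enumerate}
\item The continuous part of every spectral measure gives zero mass to $\{E:L(E)>0\}$. Every eigenfunction with eigenvalue in this set decays exponentially.
\item If $V|_\Lambda$ is not constant and some Markov coding of $f|_\Lambda$ has a fixed point, then the spectrum is pure point and all eigenfunctions decay exponentially.
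\end{enumerate}
\end{theoremalph}

\begin{Remark}\noindent
\begin{enumerate}
\item Part (2) covers the cat map $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, whose Adler--Weiss coding has fixed points. It also covers the half-line potentials $V(2^n\vartheta)$ for Lebesgue almost every $\vartheta\in\RR/\ZZ$. Indeed, the doubling map is a factor of the solenoid, which is coded by the full $2$-shift and whose SRB measure projects to Lebesgue measure.
\item The extra hypotheses in (2) serve only to apply the following theorem of Avila, Damanik and Zhang \cite{ADZ23}. For a non-constant H\"older potential over a subshift of finite type with a fixed point, and a fully supported ergodic measure with local product structure (such as a Gibbs measure), the set $\{E:L(E)=0\}$ is discrete.
\end{enumerate}
\end{Remark}

Let us place Theorem \ref{thmB} among earlier results. Chulaevsky and Spencer \cite{CS95} proved positivity of $L(E)$ for such potentials at small coupling. Bourgain and Schlag \cite{BS00} proved localization for the doubling map and the cat map at small coupling, away from the center and the edges of the band. The problem of going beyond this regime is discussed in \cite{Dam17}. The closest work we know is \cite{ADZ24}, which proves large deviations and localization when the potential is locally constant or has small supremum norm. In both cases holonomies exist. To our knowledge, localization at arbitrary coupling was open even for $V(z)=\lambda\cos2\pi z_1$ over the cat map.

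Our method comes from Zang's proof \cite{Zan25} that a non-singular $C^\infty$ three-dimensional flow with positive entropy has finitely many ergodic measures of maximal entropy. That proof lifts the measures to the projective tangent bundle. It then uses the analysis of unstable curves by Buzzi--Crovisier--Sarig \cite{BCS22} and Burguet \cite{Bur24}, based on Yomdin theory \cite{Yom87}, in which the times without good geometry contribute an error of order $1/r$. This shows that limits of lifts put no mass on slow directions, and from this Zang obtains one Pesin set that is large for all the measures at once. Related entropy arguments for the derivative cocycle appear in \cite{BCS25,BLT26}.

For a general cocycle, entropy says nothing about the exponents in the fiber. We replace it by the $C^r$ norm of a section over an unstable disc. A second difference is that limits of lifts can now lie in slow directions. We remove these by passing to a quotient, as Furstenberg and Kifer \cite{FK83} do for independent random matrices. The gain of a factor $e^{-rb}$ on $C^r$ sections under a contraction of rate $e^{-b}$ is familiar from transfer operators \cite{Rue89}. The final probabilistic step is of the kind used for random products in \cite{BQ16}.

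The constants in Theorem \ref{thmA} depend on $A$ in a way we do not control. We therefore make no claim about continuity of the exponents or about dynamical localization. Theorem \ref{thmB} does not need such control, since the energies can be split into countably many sets on which the constants are fixed.

\subsection{Outline of the proof of Theorem \ref{thmA}}

\paragraph{\it\bfseries Step 1. Compactness of the lifts.}
We lift an unstable disc by choosing a smooth section over it, and we iterate. If the normalized section is almost flat at some point, its $C^r$ norm has just dropped by a large factor. The norm cannot decay faster than a fixed exponential rate, so this happens rarely. At all other times the section lies in a compact family (Theorem \ref{thm:tame}).

\paragraph{\it\bfseries Step 2. Uniform largeness of the sets of fast growth.}
We choose a smooth field of slow subspaces of maximal dimension. Modulo this field, no member of the compact family is slow on a set of positive measure. Hence the top exponent is almost reached at one fixed time, on a large set, uniformly in the family (Theorem \ref{thm:uniform}).

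\paragraph{\it\bfseries Step 3. Large deviations.}
The Gibbs property turns Step 2 into an exponential bound on one unstable disc. Mixing transfers this bound to $\mu$.

\section{Preliminaries}
\subsection{Coding and equilibrium states}

A Markov partition of small diameter gives a mixing subshift of finite type $(\Sigma,T)$ and a H\"older map $\pi:\Sigma\to\Lambda$ with $\pi T=f\pi$. The measure $\mu$ is the image of a fully supported Gibbs measure, also written $\mu$; see \cite{Bow75}. There is $C_0\geq1$ such that
\begin{equation}\label{gibbs}
C_0^{-1}\mu(Z_-)\mu(Z_+)\le\mu(Z_-\cap Z_+)\le C_0\,\mu(Z_-)\mu(Z_+)
\end{equation}
whenever $Z_-$ depends on the coordinates $\le n$, $Z_+$ depends on the coordinates $\ge n$, and both sets prescribe the same symbol at time $n$. Summing over that symbol shows that the upper bound holds without the last condition.

A \emph{past} is an admissible sequence $y=(y_i)_{i\le0}$, and a \emph{future} is an admissible sequence $x=(x_i)_{i\ge0}$. Let $X_y$ be the set of futures with $x_0=y_0$. Points of $\Sigma$ are pairs $\xi=(y,x)$ with $x\in X_y$. We write $T^n(y,x)=(y^n,T^nx)$, so that $y^n$ is $y$ followed by $x_1\dots x_n$. Let $\mu^+$ be the law of the future. ``Almost every $x$'' always refers to $\mu^+$.

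The \emph{plaque} $\pi(\{y\}\times X_y)$ is an unstable fiber of a Markov rectangle. Since $\Lambda$ is an attractor, it has non-empty interior in its unstable manifold.

\subsection{Lifted dynamics}

Let $\BB$ be the closed unit ball of $\RR^{\dim E^u}$. Unstable manifolds are $C^\infty$ and vary continuously in the $C^\infty$ topology \cite{HPS77}. Use their exponential maps for an adapted metric, on balls of a small radius, and take the Markov rectangles much smaller than this radius. We obtain embeddings $\phi_y$ of $\BB$ into unstable manifolds, continuous in $y$ for the $C^\infty$ topology, with two properties:
\begin{itemize}
\item $\phi_y(\BB)$ contains the plaque of $y$;
\item if $y^-$ is $y$ with its last symbol removed, then $g_y=\phi_{y^-}^{-1}\circ f^{-1}\circ\phi_y$ maps $\BB$ into $\BB$, and $\|Dg_y\|\le e^{-b}$ for a constant $b>0$.
\end{itemize}
Put $t(y,x)=\phi_y^{-1}\pi(y,x)\in\BB$.

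For each symbol, choose a smooth orthonormal frame of the bundle on a ball containing all the discs $\phi_y(\BB)$ with that last symbol. The cocycle becomes a H\"older map $A:\Sigma\to GL_d(\RR)$. Let $M_y(t)$ be the matrix of the cocycle at $f^{-1}\phi_y(t)$, from the frame of $y_{-1}$ to the frame of $y_0$. The maps $M_y$ and $g_y$ are bounded in every $C^r$ norm, uniformly in $y$. We use the same letters for the actions of matrices on exterior powers. Fix $a\ge1$ such that $e^a$ bounds the norms of $(Dg_y)^{-1}$ and of all exterior powers of $M_y^{\pm1}$.

Fix an integer $r\ge1$. A \emph{field of degree $j$ over $y$} is a map $v:\BB\to\wedge^j\RR^d$ of class $C^{r-1}$ whose derivative of order $r-1$ is Lipschitz. Put
$$\|v\|_r=\max_{0\le i\le r}\operatorname*{ess\,sup}\|D^iv\|,\qquad J_qv(t)=\max_{0\le i<q}\|D^iv(t)\|\quad(1\le q\le r).$$
The set $\{\|v\|_r\le1\}$ is compact in the $C^{r-1}$ topology. We abbreviate $v(t(y,x))$ to $v(y,x)$.

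Given $x\in X_y$, the \emph{iterates} of $v$ along $x$ are
$$v^0=v,\qquad v^n=M_{y^n}\cdot(v^{n-1}\circ g_{y^n}).$$
The field $v^n$ lies over $y^n$ and depends on $x$ only through $x_0,\dots,x_n$. For $\xi=(y,x)$ we have
\begin{equation}\label{equiv}
v^n(T^n\xi)=A^n(\xi)\,v(\xi).
\end{equation}

\subsection{The slow space}

Write $L=\lambda_1$. For every $\xi\in\Sigma$ define
$$S(\xi)=\Big\{w\in\RR^d:\ \limsup_{n\to\infty}\frac1n\log|A^n(\xi)w|<L\Big\}.$$
Then $A(\xi)S(\xi)=S(T\xi)$. The next lemma follows from a perturbation theorem of Ruelle and is proved in the Appendix. It matters that it holds for \emph{all} pasts.

\begin{Lemma}\label{lem:slow}
For almost every $x$, the following holds on the set of pasts $y$ with $y_0=x_0$. The space $S(y,x)$ is a proper subspace of constant dimension and depends continuously on $y$. For every $\eta>0$ there is $c=c(x,\eta)>0$ such that, for all such $y$, all $w\in\RR^d$ and all $n\geq0$,
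$$\dist\big(A^n(y,x)w,\ A^n(y,x)S(y,x)\big)\ge c\,e^{n(L-\eta)}\dist\big(w,S(y,x)\big).$$
\end{Lemma}

\section{Compactness of the lifts}

Given $\kappa>0$, call a field $v\not\equiv0$ \emph{$q$-tame} if $J_qv(t)\ge\kappa\|v\|_r$ for all $t\in\BB$. Such a field cannot vanish on an open set. In particular it cannot vanish on a whole plaque. The main result of this section bounds the frequency of non-tame times along every single orbit.

\begin{Theorem}\label{thm:tame}
For every $r\ge1$ there are an integer $m\ge1$ and $\kappa>0$ with the following property. Let $v\not\equiv0$ be a field over $y$, and let $x\in X_y$. Suppose that $\|v^n\|_r\ge c\,e^{-\gamma n}\|v\|_r$ for all $n$, where $0<c\le1$ and $\gamma>0$. Then for all $1\le q\le r$ and $I\ge1$,
$$\#\{1\le i\le I:\ v^{im}\text{ is not $q$-tame}\}\le\frac{(2a+\gamma)I+\log(1/c)}{qb}.$$
\end{Theorem}

\begin{Remark}\label{rem:freq}
If $v(y,x)\ne0$, then by \eqref{equiv} we may take $\gamma=a$ and $c=|v(y,x)|/\|v\|_r$. Non-tame times then have upper frequency at most $3a/(qb)$. This bound plays the role of the term $\lambda^+(f)/r$ in \cite{Bur24,Zan25}.
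\end{Remark}

\subsection{Loss of norm at non-tame times: proof of Theorem \ref{thm:tame}}

\begin{Lemma}\label{lem:block}
For every $r$ there is $C_r$, and for every $m$ there is $\kappa=\kappa(m,r)>0$, such that the following holds for all fields $v$, all futures and all $1\le q\le r$.
\begin{enumerate}
\item $\|v^m\|_r\le C_re^{am}\|v\|_r$.
\item If $v^m$ is not $q$-tame, then $\|v^m\|_r\le C_re^{(a-qb)m}\|v\|_r$.
\end{enumerate}
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{thm:tame} assuming Lemma \ref{lem:block}]
Choose $m$ with $C_r\le e^{am}$, and take the corresponding $\kappa$. Let $p$ be the number to be bounded. Applying the lemma to $I$ consecutive blocks of length $m$ gives
$$c\,e^{-\gamma mI}\le\frac{\|v^{mI}\|_r}{\|v\|_r}\le e^{2amI-qbmp}.$$
Now take logarithms.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:block}]
The constant $C_r$ may change from line to line, but it does not depend on $m$. Write $v^m=\mathbf M\cdot(v\circ G)$, where $G=g_{y^1}\circ\dots\circ g_{y^m}$ and
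$$\mathbf M=M_{y^m}\cdot(M_{y^{m-1}}\circ g_{y^m})\cdots(M_{y^1}\circ g_{y^2}\circ\dots\circ g_{y^m}).$$

Any composition $G_l$ of $l$ consecutive maps $g$ satisfies
\begin{equation}\label{contr}
\|D^iG_l\|\le C_re^{-bl}\qquad(1\le i\le r).
\end{equation}
This is clear for $i=1$. For $i\geq2$, assume it for lower orders and write $G_l=g\circ G_{l-1}$. The chain rule gives $\|D^iG_l\|\le e^{-b}\|D^iG_{l-1}\|+C_re^{-2bl}$, and \eqref{contr} follows by summation.

Thus the factor of $\mathbf M$ containing $l$ maps $g$ has norm at most $e^a$, and its derivatives of orders $1,\dots,r$ are at most $C_re^{-bl}$. In Leibniz's formula at most $r$ factors are differentiated, and $\sum_le^{-bl}<\infty$. Hence $\|\mathbf M\|_r\le C_re^{am}$. Together with \eqref{contr}, this proves (1).

For (2) we may assume $v^m\not\equiv0$. There is then $t$ with $J_qv^m(t)<\kappa\|v^m\|_r$. On $G(\BB)$ we have $v=(\mathbf M^{-1}v^m)\circ G^{-1}$, and the derivatives of $\mathbf M^{-1}$ and $G^{-1}$ up to order $r$ are bounded in terms of $m$ and $r$. By (1), a small enough $\kappa=\kappa(m,r)$ therefore gives
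$$J_qv(G(t))\le e^{-qbm}\|v\|_r.$$
The set $G(\BB)$ has diameter at most $2e^{-bm}$. Taylor's formula at $G(t)$ gives
$$\|D^iv\|\le C_re^{(i-q)bm}\|v\|_r\quad\text{on }G(\BB)$$
for $0\le i<q$. For $q\le i\le r$ the same inequality is trivial. Every term in a derivative of $v\circ G$ of order at most $r$ consists of some $D^iv$ applied to $i$ derivatives of $G$. By \eqref{contr}, we get $\|v\circ G\|_r\le C_re^{-qbm}\|v\|_r$. Multiplying by $\mathbf M$ proves (2).
\end{proof}

\subsection{Limits of lifts}

From now on we fix integers $q\geq1$ and $r$ with
\begin{equation}\label{qr}
r>(q+2)a/b,
\end{equation}
and we take $m$ and $\kappa$ from Theorem \ref{thm:tame}. Note that $r>q$, since $a\ge b$.

In this subsection, $\cF(\xi)\subset\wedge^j\RR^d$ stands either for the family $\{0\}$ or for the family $\wedge^jS(\xi)$. Both are invariant under the cocycle. By Lemma \ref{lem:slow}, both are continuous in $y$ for almost every $x$.

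\begin{Lemma}\label{lem:closed}
Let $v_i$ be fields over pasts $y_{(i)}$, with $y_{(i)}\to y$ and $v_i\to v$ uniformly. If
$$\mu^+\{x\in X_{y_{(i)}}:\ v_i(y_{(i)},x)\notin\cF(y_{(i)},x)\}\to0,$$
then $v(y,x)\in\cF(y,x)$ for almost every $x\in X_y$.
\end{Lemma}

\begin{proof}
We have $X_{y_{(i)}}=X_y$ for large $i$. Pass to a subsequence along which the measures are summable. For almost every $x$, the relation $v_i(y_{(i)},x)\in\cF(y_{(i)},x)$ then holds for all large $i$. Both sides converge.
\end{proof}

\begin{Proposition}\label{prop:zoom}
Let $v$ be a $q$-tame field over $y$. Suppose that $v(y,x)\in\cF(y,x)$ for a set of $x$ of positive measure. Then there is an $r$-tame field $v^\infty$, over some past $y^\infty$, with $v^\infty(y^\infty,x)\in\cF(y^\infty,x)$ for almost every $x\in X_{y^\infty}$. If all values of $v$ are decomposable, so are those of $v^\infty$.
\end{Proposition}

\begin{proof}
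Let $Z$ be the given set of futures. By martingale convergence, there is $x$ such that the relative measure of $Z$ in the cylinder $[x_0\dots x_n]$ tends to $1$. Iterate $v$ along this $x$. By \eqref{gibbs}, \eqref{equiv} and the invariance of $\cF$,
\begin{equation}\label{dens}
\mu^+\{x'\in X_{y^n}:\ v^n(y^n,x')\notin\cF(y^n,x')\}\to0 .
\end{equation}

Let $i<q$ be the lowest order of a non-zero derivative of $v$ at $t(y,x)$. Since all lower derivatives vanish there, $D^iv^n$ at $t(T^n(y,x))$ is obtained from $D^iv$ at $t(y,x)$ by composing with $A^n(y,x)$ on the left and with the derivative of $g_{y^1}\circ\dots\circ g_{y^n}$ in each of the $i$ arguments. Therefore $\|v^n\|_r\ge c\,e^{-qan}\|v\|_r$ for some $0<c\leq 1$.

Apply Theorem \ref{thm:tame} with $r$ in place of $q$ and with $\gamma=qa$. By \eqref{qr}, infinitely many $v^n$ are $r$-tame. Along a subsequence of these, $y^n\to y^\infty$ and $v^n/\|v^n\|_r\to v^\infty$ in $C^{r-1}$. The limit satisfies $\|v^\infty\|_r\le1$ and $J_rv^\infty\ge\kappa$, so it is $r$-tame. Now use \eqref{dens} and Lemma \ref{lem:closed}. Finally, the cone of decomposable multivectors is closed and invariant under $GL_d(\RR)$.
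\end{proof}

\begin{Lemma}\label{lem:nonzero}
A $q$-tame field $v$ over $y$ satisfies $v(y,x)\ne0$ for almost every $x\in X_y$.
\end{Lemma}

\begin{proof}
Otherwise Proposition \ref{prop:zoom}, with $\cF=\{0\}$, gives an $r$-tame field that vanishes almost everywhere on its plaque. Since $\mu^+$ has full support, it vanishes on the whole plaque. This is impossible.\end{proof}

\section{Uniform largeness of the sets of fast growth}
\subsection{Slow fields and flags}

A field $\omega$ of degree $j$ over $y$ is called \emph{slow} if
\begin{itemize}
\item all its values are decomposable;
\item it does not vanish identically on the plaque of $y$;
\item $\omega(y,x)\in\wedge^jS(y,x)$ for almost every $x\in X_y$.
\end{itemize}
The constant $1$ is a slow field of degree $0$. There is no slow field of degree $d$, since $S$ is a proper subspace. Let $k\in\{0,\dots,d-1\}$ be the \emph{largest degree of a slow field}, over all pasts. This number may depend on $r$.

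A \emph{flag} is a pair of the form
$$(\alpha\, e_1\wedge\dots\wedge e_k,\ \beta\, e_1\wedge\dots\wedge e_{k+1}),\qquad \alpha,\beta\in\RR,\quad e_1,\dots,e_{k+1}\text{ orthonormal}.$$
Flags form a closed set, invariant under $GL_d(\RR)$ and under scaling of either component.

Let $(\omega,\zeta)$ be a flag with both components non-zero, attached to a point $\xi$. Put $F=\operatorname{span}(e_1,\dots,e_k)$ and $e=e_{k+1}$, and define
\begin{equation}\label{hn}
h_n=\log\frac{|A^n(\xi)\zeta|}{|\zeta|}-\log\frac{|A^n(\xi)\omega|}{|\omega|}=\log\dist\big(A^n(\xi)e,\ A^n(\xi)F\big).
\end{equation}
The first expression shows that $h_n$ is additive along orbits when the flag is transported by the cocycle. The second shows that
\begin{equation}\label{hbound}
-an\le h_n\le\log\|A^n(\xi)\|\le an .
\end{equation}

Let $\cT$ be the set of triples $s=(y,\omega,\zeta)$, where $\omega$ and $\zeta$ are fields over $y$ of degrees $k$ and $k+1$, such that
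\begin{itemize}
\item $\|\omega\|_r,\|\zeta\|_r\le1$ and $J_q\omega,J_q\zeta\ge\kappa$ on $\BB$;
\item $(\omega(t),\zeta(t))$ is a flag for every $t\in\BB$;
\item $\omega(y,x)\in\wedge^kS(y,x)$ for almost every $x\in X_y$.
\end{itemize}
By Lemma \ref{lem:closed}, $\cT$ is compact for convergence of the pasts and $C^{r-1}$ convergence of the fields.

\begin{Lemma}\label{lem:transverse}
If $(y,\omega,\zeta)\in\cT$, then $\omega(y,x)\ne0$ and $\zeta(y,x)\notin\wedge^{k+1}S(y,x)$ for almost every $x\in X_y$.
\end{Lemma}

\begin{proof}
The first assertion is Lemma \ref{lem:nonzero}. If the second failed, Proposition \ref{prop:zoom} with $\cF=\wedge^{k+1}S$ would give a slow field of degree $k+1$. This contradicts the choice of $k$.
\end{proof}

\subsection{Growth at a fixed time}

\begin{Theorem}\label{thm:uniform}
For every $\eta>0$ there are positive multiples $n$ and $\ell$ of $m$ with the following property. For each $s=(y,\omega,\zeta)\in\cT$ there is a union $\cB(s)\subset X_y$ of cylinders $[x_0\dots x_\ell]$, with $\mu^+(\cB(s))\le\eta/C_0$, such that for every $x\in X_y\setminus\cB(s)$ both $\omega(y,x)$ and $\zeta(y,x)$ are non-zero and
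$$h_n\ge(L-\eta)n .$$
\end{Theorem}

\begin{proof}
For $\delta>0$ and $n\geq1$, put
$$Z(s,\delta,n)=\big\{x\in X_y:\ \min(|\omega(y,x)|,|\zeta(y,x)|)<\delta\ \text{ or }\ h_n<(L-\eta/2)n\big\}.$$
We claim that, for some $\delta$ and some multiple $n$ of $m$, these sets have measure at most $\eta/C_0$ for all $s\in\cT$.

If not, there are $s_i=(y_{(i)},\omega_i,\zeta_i)\in\cT$, $\delta_i\to0$ and $n_i\to\infty$ with $\mu^+(Z(s_i,\delta_i,n_i))>\eta/C_0$. We may assume that $s_i\to s=(y,\omega,\zeta)\in\cT$ and that $X_{y_{(i)}}=X_y$. Take $x\in X_y$ outside the null sets of Lemma \ref{lem:slow}, of Lemma \ref{lem:transverse} for $s$, and of the last condition defining $\cT$ for $s$ and all the $s_i$.

The flags of $s_i$ at $(y_{(i)},x)$ converge to the flag of $s$ at $(y,x)$, whose components are both non-zero. Let $(F_i,e_{(i)})$ and $(F,e)$ be their data in \eqref{hn}, for large $i$. Up to sign, $e_{(i)}\to e$. We have $F\subset S(y,x)$ and $F\oplus\RR e\not\subset S(y,x)$, so $e\notin S(y,x)$. By continuity of $S$ in the past, $\dist(e_{(i)},S(y_{(i)},x))$ stays bounded away from zero. Since $F_i\subset S(y_{(i)},x)$, Lemma \ref{lem:slow} and \eqref{hn} give
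$$h_{n_i}\ge(L-\eta/4)n_i-C(x)$$
for the flag of $s_i$. Thus $x\notin Z(s_i,\delta_i,n_i)$ for large $i$. By dominated convergence the measures of these sets tend to zero. This contradiction proves the claim.

Fix such $\delta$ and $n$. The fields in $\cT$ are uniformly Lipschitz, and $t(y,x)$ and $A^n(y,x)$ are uniformly continuous. Hence there is a multiple $\ell$ of $m$, independent of $s$, with this property: if a cylinder $[x_0\dots x_\ell]\subset X_y$ contains a point outside $Z(s,\delta,n)$, then $|\omega|,|\zeta|\ge\delta/2$ and $h_n\ge(L-\eta)n$ on the whole cylinder. Let $\cB(s)$ be the union of the cylinders of this length contained in $Z(s,\delta,n)$.
\end{proof}

\section{Large deviations and localization}
\subsection{Proof of Theorem \ref{thmA}}

Each $\wedge^jA$ is a $C^\infty$ cocycle with top exponent $\lambda_1+\dots+\lambda_j$. It is therefore enough to treat $j=1$, and to consider large times $N$.

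\paragraph{\it\bfseries Upper deviations.}
Choose $l$ with $\frac1l\int\log\|A^l\|\,d\mu<L+\eps/2$. By subadditivity,
$$\log\|A^N\|\le\frac1l\sum_{i=0}^{N-1}\log\|A^l\circ T^i\|+C.$$
The bound follows from the large deviation estimate for the H\"older function $\log\|A^l\|$; see \cite{You90}.

\paragraph{\it\bfseries Choice of constants.}
Since $A$ is H\"older, there is an integer $K$ such that, for large $N$, any $\xi,\xi'$ that agree on $[-KN,KN]$ satisfy $\|A^N(\xi)-A^N(\xi')\|\le e^{-aN}$. For such points,
\begin{equation}\label{factor2}
\|A^N(\xi')\|\le2\|A^N(\xi)\|.
\end{equation}
Choose $\eta\in(0,1)$ with $\eta+8a\eta(K+2)<\eps$. Then choose $q\ge6a/(b\eta)$, and then $r$ satisfying \eqref{qr}. These determine $m$, $\kappa$, $k$ and $\cT$. Take $n$ and $\ell$ from Theorem \ref{thm:uniform}, and put $J=\ell/m$. Below, $C$ may depend on all these choices but not on $N$.

\paragraph{\it\bfseries The estimate on one plaque.}
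Take a slow field of degree $k$ and a point of its plaque where it is non-zero. As $k<d$, its exterior product with some constant vector is also non-zero at that point. Iterate both fields along the future of that point. After finitely many steps we obtain a past $y$ and fields $\omega,\zeta$ over $y$ that \emph{vanish nowhere on $\BB$} and form a flag at every point. By \eqref{gibbs} and the invariance of $S$, the field $\omega$ is slow, and so are its iterates along any future.

Let $\mathbb P$ be the normalized restriction of $\mu^+$ to $X_y$. For $x\in X_y$, call $i\geq1$ \emph{tame} if both $\omega^{im}$ and $\zeta^{im}$ are $q$-tame. In that case
$$s_i=\big(y^{im},\ \omega^{im}/\|\omega^{im}\|_r,\ \zeta^{im}/\|\zeta^{im}\|_r\big)\in\cT .$$
By Theorem \ref{thm:tame} and Remark \ref{rem:freq}, for \emph{every} $x$ at most $\eta I+C$ of the indices $1\le i\le I$ are not tame.

Put $\beta_i=1$ if $i$ is tame and $T^{im}x\in\cB(s_i)$, and $\beta_i=0$ otherwise. Whether $i$ is tame, and the triple $s_i$, are determined by $x_0,\dots,x_{im}$. Hence $\beta_i$ is determined by $x_0,\dots,x_{(i+J)m}$. By \eqref{gibbs},
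$$\mathbb E\big(e^{\beta_i}\mid x_0,\dots,x_{im}\big)\le1+(e-1)\eta\le e^{2\eta}.$$
Sum $\beta_i$ over the indices $i\le I$ in one residue class modulo $J$. Successive conditioning shows that the exponential of this sum has expectation at most $e^{2\eta(I/J+1)}$. Markov's inequality and a union bound over the $J$ classes give
\begin{equation}\label{martingale}
\mathbb P\Big(\sum_{i=1}^I\beta_i\ge3\eta I\Big)\le Ce^{-\eta I/J}.
\end{equation}

Take $I=\lceil(K+2)N/m\rceil$, and let $x$ lie outside the event in \eqref{martingale}. Write $\xi=(y,x)$, and transport the flag $(\omega(\xi),\zeta(\xi))$ along the orbit. By Theorem \ref{thm:uniform}, all but at most $4\eta I+C$ of the indices $1\le i\le I$ satisfy $h_n(T^{im}\xi)\ge(L-\eta)n$. By \eqref{hbound}, the others satisfy $h_n(T^{im}\xi)\ge(L-\eta)n-2an$.

Let $1\le N_1\le(K+1)N$, and sum these inequalities over the $i$ with $N_1\le im<N_1+N$. By additivity, the left sides add up to $\frac nm h_N(T^{N_1}\xi)$, with an error at most $C$. Using \eqref{hbound} again, we obtain
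\begin{equation}\label{window}
\log\|A^N(T^{N_1}\xi)\|\ge h_N(T^{N_1}\xi)\ge\big(L-\eta-8a\eta(K+2)\big)N-C .
\end{equation}

\paragraph{\it\bfseries From one plaque to $\mu$.}
Let $\cG_N$ be the union of the cylinders on $[-KN,KN]$ that meet $\{\log\|A^N\|<(L-\eps)N\}$. Choose $n_0\geq1$ such that any two symbols are joined by an admissible path of $n_0$ steps, and put $N_1=KN+n_0$. The event $T^{N_1}(y,x)\in\cG_N$ depends only on $x_{n_0},\dots,x_{n_0+2KN}$. By \eqref{gibbs},
$$\mu(\cG_N)\le C\,\mathbb P\big(T^{N_1}(y,x)\in\cG_N\big).$$
On this event, \eqref{factor2} gives $\log\|A^N(T^{N_1}\xi)\|\le(L-\eps)N+\log2$. For large $N$ this is incompatible with \eqref{window}, by the choice of $\eta$. So the event is contained in that of \eqref{martingale}, and $\mu(\cG_N)\le Ce^{-N/C}$. This proves Theorem \ref{thmA}.\qed

\subsection{Proof of Theorem \ref{thmB}}

We eliminate double resonances following the scheme of Bourgain and Schlag \cite{BS00}. We work on $\Sigma$ and write the proof for the whole line. For the half-line, take $j_-=0$ below and consider only positive sites.

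A \emph{generalized eigenfunction} is a non-zero real solution of $H_\xi\psi=E\psi$ with $|\psi(j)|\le C(1+|j|)$. By Schnol's theorem \cite{DF22}, the spectral measures are carried by the energies that admit one. For part (1) it suffices to show that, almost surely, every generalized eigenfunction with $L(E)>0$ decays exponentially. The corresponding energies are then eigenvalues, and so form a countable set.

For an integer $R\geq1$ and a rational $\gamma>0$, let $\cE$ be the set of $E\in[-R,R]$ such that
\begin{equation}\label{energyset}
\mu\big\{\big|\log\|A_E^n\|-\gamma n\big|>\gamma n/10\big\}\le Re^{-n/R}\quad\text{for all }n\ge1 .
\end{equation}
By Theorem \ref{thmA}, these countably many sets cover $\{L>0\}$. We fix one of them.

\paragraph{\it\bfseries Good sites.}
Put $B_-=A_E^n(T^{j-n}\xi)$ and $B_+=A_E^n(T^j\xi)$. Call the site $j$ \emph{$(E,n)$-good} if
$$\max(\|B_-\|,\|B_+\|)\le e^{-\gamma n/2}\|B_+B_-\|.$$
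For a solution $\psi$, the vectors $u_j=(\psi(j),\psi(j-1))$ satisfy $u_{j+1}=A_E(T^j\xi)u_j$. By Lemma \ref{lem:sl2}, at a good site
\begin{equation}\label{good}
|u_j|\le2e^{-\gamma n/2}\max(|u_{j-n}|,|u_{j+n}|).
\end{equation}

Choose a new integer $K\geq1$ with the following property for large $n$. If $E,E'\in[-R,R]$ differ by at most $2e^{-Kn}$, and $\xi,\xi'$ agree on $[-Kn,Kn]$, then at the site $0$ the norms of $B_-$, $B_+$ and $B_+B_-$ for $(E,\xi)$ and for $(E',\xi')$ agree within a factor $2$.

For $E_*\in\RR$, let $\cB_n(E_*)$ be the union of the cylinders on $[-Kn,Kn]$ containing a point for which $0$ is not $(E,n)$-good for some $E\in\cE$ with $|E-E_*|\le e^{-Kn}$. We claim that
\begin{equation}\label{badmeasure}
\mu(\cB_n(E_*))\le Ce^{-n/R}\quad\text{for every }E_*\in\RR .
\end{equation}
If there is no $E\in\cE$ that close to $E_*$, the set is empty. Otherwise fix one. Outside a set of measure $3Re^{-n/R}$, \eqref{energyset} gives $\|B_\pm\|\le e^{1.1\gamma n}$ and $\|B_+B_-\|\ge e^{1.8\gamma n}$ at this energy. For large $n$, the choice of $K$ shows that such points are not in $\cB_n(E_*)$.

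\paragraph{\it\bfseries Locating the energy.}
Fix an integer $P>R(K+1)$, and let $E_*$ run over an $e^{-Kn}$-dense subset of $[-R,R]$ with at most $Ce^{Kn}$ points. The events $T^{3Kni}\xi\in\cB_n(E_*)$, for $1\le i\le P$, depend on disjoint ranges of coordinates. By \eqref{gibbs} and \eqref{badmeasure}, the probability that all of them occur for some $E_*$ is at most $Ce^{Kn-Pn/R}\le Ce^{-n}$. The same holds for negative $i$. By the Borel--Cantelli lemma, almost surely, for all large $n$, every $E\in\cE$ has $(E,n)$-good sites
$$j_+\in[3Kn,3KPn]\quad\text{and}\quad j_-\in[-3KPn,-3Kn].$$

Let $\psi$ be a generalized eigenfunction with $E\in\cE$, normalized by $|u_0|=1$. By \eqref{good}, $|u_{j_\pm}|\le C_\psi\,ne^{-\gamma n/2}$. The restriction of $\psi$ to $[j_-,j_+-1]$ has norm at least $1$. It solves the eigenvalue equation of the Dirichlet restriction of $H_\xi$ to this interval, up to an error of norm at most $|u_{j_-}|+|u_{j_+}|$. So for large $n$, the energy $E$ is within $e^{-\gamma n/3}$ of an eigenvalue of that restriction.

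Choose one point in each cylinder on $[-n^2,n^2]$. Let $\Theta_n(\xi)$ be the set of eigenvalues of the Dirichlet restrictions, to all subintervals of $[-3KPn,3KPn]$, of the operator at the chosen point of the cylinder of $\xi$. This set has at most $Cn^3$ elements and depends only on $\xi_{-n^2},\dots,\xi_{n^2}$. Replacing $\xi$ by the chosen point changes the potential on these intervals by at most $Ce^{-n^2/C}$. Hence
\begin{equation}\label{locate}
\dist(E,\Theta_n(\xi))\le2e^{-\gamma n/3}\quad\text{for all large }n.
\end{equation}

\paragraph{\it\bfseries Absence of a second resonance.}
Put $n'=\lfloor\gamma n/(4K)\rfloor$, so that $e^{-Kn'}\ge2e^{-\gamma n/3}$ for large $n$. For $|j|\ge2n^2$ and large $n$, the event $T^j\xi\in\cB_{n'}(E_*)$ depends only on coordinates on one side of $[-n^2,n^2]$. Condition on the cylinder on $[-n^2,n^2]$, and use \eqref{gibbs} and \eqref{badmeasure}. The probability that this event occurs for some $E_*\in\Theta_n(\xi)$ and some $2n^2\le|j|\le n^3$ is at most $Cn^6e^{-n'/R}$. This is summable in $n$.

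With \eqref{locate} we conclude the following. Almost surely, for every generalized eigenfunction $\psi$ with $E\in\cE$, and for all large $n$ (depending on $\psi$), all the sites $2n^2\le|j|\le n^3$ are $(E,n')$-good.

Given a large $|j|$, take $n=\lfloor\sqrt{|j|}/2\rfloor$. All sites within $|j|/2$ of $j$ are then $(E,n')$-good. Applying \eqref{good} repeatedly, $\lfloor|j|/(2n')\rfloor$ times, gives
$$|u_j|\le\big(2e^{-\gamma n'/2}\big)^{\lfloor|j|/(2n')\rfloor}C_\psi|j|\le e^{-\gamma|j|/5}$$
for large $|j|$. This proves part (1).

\paragraph{\it\bfseries The whole spectrum.}
Under the hypotheses of part (2), the set $\{L=0\}$ is countable by the theorem of \cite{ADZ23} stated in the Introduction. It thus carries no continuous spectral measure. By Lemma \ref{lem:zero}, almost surely it contains no eigenvalue. Part (2) now follows from part (1).\qed

\section{Appendix}

Consider sequences $B=(B_n)_{n\ge0}$ of $d\times d$ matrices that are bounded together with their inverses. Write $B^{(n)}=B_{n-1}\cdots B_0$. Call $B$ \emph{regular} if $\frac1n\log\|{\wedge^j}B^{(n)}\|$ converges for every $j$. Changing finitely many terms affects neither regularity nor the limits.

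\begin{Theorem}[Ruelle {\cite[Proposition 1.3, Theorem 4.1]{Rue79}}]\label{thm:ruelle}
Let $B$ be regular. Then $\lim(B^{(n)*}B^{(n)})^{1/2n}$ exists. Let $e^{\chi_1}>\dots>e^{\chi_s}$ be its eigenvalues and $\Pi_i(B)$ its spectral projections. For $w\ne0$,
$$\lim_{n\to\infty}\tfrac1n\log|B^{(n)}w|=\max\{\chi_i:\Pi_i(B)w\ne0\}.$$
Given $\beta>0$, put $\|B'-B\|_\beta=\sup_ne^{\beta n}\|B'_n-B_n\|$. There is $\delta>0$ such that, on the set $\{\|B'-B\|_\beta<\delta\}$:
\begin{itemize}
\item $B'$ is regular, with the same numbers $\chi_i$ and the same multiplicities;
\item the projections $\Pi_i(B')$ are Lipschitz functions of $B'$;
\item for every $\eta>0$ there is $C$, independent of $B'$ and $n$, with $\|B'^{(n)}\Pi_i(B')\|\le Ce^{n(\chi_i+\eta)}$.
\end{itemize}
\end{Theorem}

\begin{proof}[Proof of Lemma \ref{lem:slow}]
Fix $x$ and write $B_n(y)=A(T^n(y,x))$. Since $A$ is H\"older, there is $\beta>0$ such that
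\begin{equation}\label{stable}
\|B_n(y)-B_n(y')\|\le Ce^{-2\beta(n+l)}
\end{equation}
whenever $y$ and $y'$ agree on $[-l,0]$.

For almost every $x$, Oseledets' theorem gives a past $y_*$ for which $B(y_*)$ is regular with exponents $\lambda_1,\dots,\lambda_d$. Let $y$ be any other past with $y_0=x_0$. Replace the first $n_0$ terms of $B(y)$ by those of $B(y_*)$. By \eqref{stable}, for large $n_0$ the new sequence is $\delta$-close to $B(y_*)$. Thus $B(y)$ is regular with the same exponents, and $S(y,x)=\ker\Pi_1(B(y))$. Its codimension is the multiplicity $p\geq1$ of $L$.

By \eqref{stable}, the map $y\mapsto B(y)$ is continuous for $\|\cdot\|_\beta$. Apply Theorem \ref{thm:ruelle} at every $B(y)$, and use compactness of the set of pasts. It follows that $S(y,x)$ is continuous in $y$, and that $\|A^n(y,x)\Pi_i\|\le Ce^{n(\chi_i+\eta)}$ uniformly in $y$. By Hadamard's inequality, the Jacobian of $A^n(y,x)$ on $S(y,x)$ is at most
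$$C\exp\big(n(\lambda_{p+1}+\dots+\lambda_d+(d-p)\eta)\big).$$
Also, by \eqref{stable}, $\log|\det A^n(y,x)|$ differs from its value at $y_*$ by a bounded amount. So $|\det A^n(y,x)|\ge c\,e^{n(\lambda_1+\dots+\lambda_d-\eta)}$.

The induced map $\RR^d/S\to\RR^d/A^nS$ therefore has Jacobian at least $c\,e^{n(pL-(d-p+1)\eta)}$. Its norm is at most $Ce^{n(L+\eta)}$, and it acts between spaces of dimension $p$. Its least singular value is thus at least $c\,e^{n(L-d\eta)}$. As $\eta$ is arbitrary, the lemma follows.
\end{proof}

\begin{Lemma}\label{lem:sl2}
For $B_\pm\in SL_2(\RR)$ and $u\in\RR^2$,
$$\|B_+B_-\|\,|u|\le\|B_-\|\,|B_+u|+\|B_+\|\,|B_-^{-1}u| .$$
\end{Lemma}

\begin{proof}
We may assume $|u|=1$. Let $w$ be a unit vector orthogonal to $u$. Then
$$B_+B_-=(B_+u)(B_-^*u)^*+(B_+w)(B_-^*w)^*,$$
and $|B_-^*w|=|B_-^{-1}u|$ because $\det B_-=1$.
\end{proof}

\begin{Lemma}\label{lem:zero}
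If $L(E)=0$, then for almost every $\xi$ the number $E$ is an eigenvalue of neither $H_\xi$ nor $H_\xi^+$.
\end{Lemma}

\begin{proof}
The set of $\xi$ for which $A_E^n(\xi)w\to0$ for some $w\ne0$ is invariant. Suppose it has positive measure, hence full measure. The direction of $w$ is unique because $\det A_E=1$, so it defines an invariant measurable line field. The logarithmic expansion along this field is a bounded function whose Birkhoff sums tend to $-\infty$ almost everywhere. By Kesten's theorem \cite{Kes75}, such a function has negative mean. Hence $L(E)>0$, a contradiction.
\end{proof}

\end{document}
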